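\documentclass[11pt,reqno]{amsproc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Rr}{{\mathbb R}}
\newcommand{\Hh}{{\mathcal H}}

\begin{document}

\title[A maximum principle for self-similar 3D Euler]{On a maximum principle for self-similar incompressible 3D Euler}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give short proofs of the lower bounds of Constantin, Ignatova and Vicol for the similarity exponent $\gamma$ of a 3D Euler singularity. The bound $\gamma\geq 1/2$ for outgoing profiles follows by looking at a maximum point of the vorticity, weighted by an exponential of the Bernoulli function. The same maximum principle gives $\gamma \geq 1/2$ for axisymmetric profiles, and a mollification gives $\gamma\geq 2/5$ for finite energy solutions. By a separate argument, we show that $\gamma\geq 1/2$ for every nontrivial $C^2$ profile of sublinear growth, with no outgoing or symmetry assumption.
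\end{abstract}

\maketitle

\section{Introduction}

A self-similar singularity consists of a profile and an exponent. The profile is hard to find, but much can be said about the exponent without finding it. We are concerned with the incompressible Euler equations in $\Rr^3$,
\begin{equation}
\partial_t u + u\cdot\nabla u + \nabla p = 0,\qquad \nabla\cdot u = 0,\qquad \omega = \nabla\times u,
\label{eq:Euler}
\end{equation}
and with solutions whose vorticity reaches size $(T_*-t)^{-1}$ on a length scale $(T_*-t)^\gamma$ as $t\to T_*^-$. The value $\gamma = 1/2$ is a threshold. Below it, viscosity is formally negligible at the scale of the collapse, and an Euler profile would be a candidate for a Navier-Stokes singularity.

Self-similar blowup was excluded under decay or integrability conditions on the profile in~\cite{Chae07,ChaeShvydkoy13}. Constantin, Ignatova and Vicol~\cite{CIV26} proved three lower bounds for $\gamma$ which allow the natural behavior at infinity. Finite kinetic energy forces $\gamma\geq 2/5$. A $C^2$ profile has $\gamma\geq 1/2$ if its transport velocity is locally outgoing, a weak form of a condition introduced by Elgindi~\cite{Elgindi25}. An axisymmetric $C^2$ profile also has $\gamma \geq 1/2$. The first bound was sharpened in~\cite{IK26}. The third was extended to rougher profiles of sublinear growth in~\cite{CIV26b}, and Hou and Yang~\cite{HouYang26} excluded $\gamma=1/2$ for smooth axisymmetric profiles.

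The outgoing theorem~\cite[Theorem~3.9]{CIV26} has the longest proof of the three, and we know of no other proof of it. One follows each Lagrangian trajectory backwards, traps it near a stagnation point by counting its crossings of small annuli, estimates the gradient of the flow map, and inverts the Cauchy formula. Stagnation points which carry vorticity are treated separately.

In this paper we replace these steps by the first derivative test, applied to the function
\[
|\Omega|^2\, e^{2n(1-2\gamma)\Hh},
\]
where $\Omega$ is the vorticity profile and $\Hh$ is the self-similar Bernoulli function. As $n\to\infty$, the maximum points accumulate at a stagnation point where the strain has an eigenvalue of at least $1$; see Proposition~\ref{prop:stagnation}. At an outgoing stagnation point these eigenvalues are at most $2\gamma$, and the result follows; see Theorem~\ref{thm:outgoing}. No trajectories are used, and the stagnation points need not be isolated.

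We also shorten the proofs of the other two bounds. Theorem~\ref{thm:energy} is obtained without singular integrals, and Theorem~\ref{thm:axi} without the meridional flow. Together, Sections~\ref{sec:energy}--\ref{sec:axi} recover all three results at full strength.

In Section~\ref{sec:general} we prove that the outgoing and symmetry assumptions can both be dropped; see Theorem~\ref{thm:general}. To our knowledge this is new. That proof does use trajectories, and the earlier sections do not depend on it.

The transport identities we use all appear in~\cite{CIV26}, as does the observation that the stretching rate equals $1$ at a maximum of $|\Omega|$. The Bernoulli function is central to the Liouville theorems~\cite{NRS96,Tsai98} for Navier-Stokes, and maximum principles were applied to self-similar Euler flows in~\cite{Chae15,ChaeTsai14}. Correcting a stretching rate by the derivative of a Lyapunov function is a known device in dynamical systems~\cite{LeonovBoichenko92}. Our contribution to the outgoing theorem is to use the Bernoulli function in this way, as a weight with a large parameter.

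\section{On blowup with finite kinetic energy}
\label{sec:energy}

As in~\cite[Theorem~2.1]{CIV26}, we consider a classical solution of~\eqref{eq:Euler} on $[0,T_*)$, with $C^1$ vorticity and finite kinetic energy, which blows up at time $T_*<\infty$. We use the same two standard facts as that paper. The norm $\|u(\cdot,t)\|_{L^2}$ is conserved, and by the Beale-Kato-Majda criterion~\cite{BKM84},
\begin{equation}
\int_0^{T_*}\|\omega(\cdot,t)\|_{L^\infty}\,dt=\infty .
\label{eq:BKM}
\end{equation}
For globally self-similar vorticities, the following bound goes back to~\cite{Constantin94}.

\begin{theorem}
\label{thm:energy}
Suppose that $\|\nabla\omega(\cdot,t)\|_{L^\infty}\leq C(T_*-t)^{-1-\gamma}$ on $[0,T_*)$ for some $\gamma>0$. Then $\gamma\geq 2/5$. If moreover $\sup_{t<T_*}\|u(\cdot,t)\|_{L^p}<\infty$ for some $p\geq 2$, then $\gamma\geq p/(p+3)$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:energy}]
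By conservation of energy, the first claim is the case $p=2$ of the second. Let $\rho_\ell$ be a standard mollifier at scale $\ell$. Writing $\omega=(\omega-\rho_\ell*\omega)+\nabla\times(\rho_\ell*u)$ and using H\"older's inequality, we obtain the familiar interpolation bound
\[
\|\omega\|_{L^\infty}\leq C\ell\,\|\nabla\omega\|_{L^\infty}+C\ell^{-\frac{p+3}{p}}\|u\|_{L^p}.
\]
If $\gamma<p/(p+3)$, take $\ell=(T_*-t)^b$ with $\gamma<b<p/(p+3)$. Both terms on the right are then integrable on $[0,T_*)$, which contradicts~\eqref{eq:BKM}.
\end{proof}

\section{On globally self-similar profiles}
\label{sec:profiles}

\subsection{The profile equations}
The velocity $u(x,t)=(T_*-t)^{\gamma-1}U(y)$, with $y=x/(T_*-t)^\gamma$ and $\gamma>0$, solves~\eqref{eq:Euler} when
\begin{equation}
(1-\gamma)U+V\cdot\nabla U+\nabla P=0,\qquad \nabla\cdot U=0,\qquad V:=\gamma y+U .
\label{eq:U}
\end{equation}
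By a \emph{profile} we mean a solution $U\in C^2(\Rr^3)$ of~\eqref{eq:U} such that\footnote{Both conditions follow from the bound $|U(y)|\leq C|y|\langle y\rangle^{-1/\gamma}$ assumed in~\cite{CIV26}. The bounds on $\nabla U$ and $\nabla^2U$ assumed there will not be needed.}
\begin{equation}
U(0)=0,\qquad |U(y)|=o(|y|)\quad\mbox{as } |y|\to\infty .
\label{eq:sublinear}
\end{equation}
Note that $P\in C^2$ by~\eqref{eq:U}. The zeros of $V$ are called \emph{stagnation points}.

Let $\Omega=\nabla\times U$. If $\Omega\equiv0$, then $U$ is harmonic, and~\eqref{eq:sublinear} gives $U\equiv 0$ by Liouville's theorem. Also, $V\cdot y>0$ for large $|y|$. Therefore, given a nontrivial profile, we may fix a closed ball $B$ centered at the origin such that
\begin{equation}
V\cdot y>0\quad\mbox{on }\partial B,\qquad\mbox{and}\qquad \Omega\not\equiv0\quad\mbox{in the interior of }B .
\label{eq:B}
\end{equation}

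\subsection{Two transport identities}
Denote by $\sigma(y)$ the largest eigenvalue of the strain matrix $\mathbb S=\frac12(\nabla U+\nabla U^{\intercal})$. It is a continuous function of $y$. The curl of~\eqref{eq:U} is
\begin{equation}
\Omega+V\cdot\nabla\Omega=\Omega\cdot\nabla U,
\label{eq:Omega}
\end{equation}
and so
\begin{equation}
V\cdot\nabla|\Omega|^2=2\,\Omega\cdot\mathbb S\Omega-2|\Omega|^2\leq 2(\sigma-1)|\Omega|^2 .
\label{eq:stretch}
\end{equation}
Next, substituting $U=V-\gamma y$ in~\eqref{eq:U} gives $V\cdot\nabla V+(1-2\gamma)V+\nabla P=\gamma(1-\gamma)y$. The Bernoulli function $\Hh:=\frac12|V|^2+P-\frac12\gamma(1-\gamma)|y|^2$ thus satisfies
\begin{equation}
\nabla\Hh=\tfrac12\nabla|V|^2-V\cdot\nabla V-(1-2\gamma)V .
\label{eq:gradH}
\end{equation}
The first two terms on the right cancel in the dot product with $V$, and hence
\begin{equation}
V\cdot\nabla\Hh=-(1-2\gamma)|V|^2 .
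\label{eq:H}
\end{equation}

\subsection{The maximum principle}

\begin{lemma}
\label{lem:max}
If $F$ attains its maximum over $B$ at a point $y$ where it is differentiable, then $V\cdot\nabla F\geq0$ at $y$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:max}]
By~\eqref{eq:B}, the point $y-tV(y)$ lies in $B$ for small $t>0$, even if $y \in \partial B$. Hence $F(y-tV(y))\leq F(y)$. Differentiate at $t=0$.
\end{proof}

\begin{proposition}
\label{prop:stagnation}
A nontrivial profile with $\gamma\neq1/2$ has a stagnation point $y_*$ with $\sigma(y_*)\geq1$.
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:stagnation}]
For $n\geq1$, let $F_n=|\Omega|^2e^{2n(1-2\gamma)\Hh}$. By~\eqref{eq:stretch} and~\eqref{eq:H},
\[
V\cdot\nabla F_n\leq 2\bigl(\sigma-1-n(1-2\gamma)^2|V|^2\bigr)F_n .
\]
Let $y_n$ be a maximum point of $F_n$ over $B$. Since $F_n(y_n)>0$, Lemma~\ref{lem:max} gives
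\[
\sigma(y_n)\geq 1+n(1-2\gamma)^2|V(y_n)|^2 .
\]
As $\sigma$ is bounded on $B$, it follows that $V(y_n)\to0$. Take $y_*$ to be any limit point of the sequence $y_n$.
\end{proof}

\subsection{The outgoing property}
Let $c_*\geq0$. We say that a stagnation point $y_*$ is \emph{outgoing with constant $c_*$} if
\begin{equation}
V(y)\cdot(y-y_*)\geq c_*|y-y_*|^2\qquad\mbox{for all $y$ near $y_*$.}
\label{eq:outgoing}
\end{equation}
The local outgoing property of~\cite[Definition~3.7]{CIV26} asks for this at every stagnation point, and asks in addition that there be finitely many of them.

\begin{theorem}
\label{thm:outgoing}
If every stagnation point of a nontrivial profile is outgoing with constant $c_*\geq0$, then $\gamma\geq1/2$. More precisely, either $\gamma=1/2$ or $\gamma\geq1/2+c_*$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:outgoing}]
Suppose $\gamma\neq1/2$, and let $y_*$ be given by Proposition~\ref{prop:stagnation}. Put $y=y_*+tz$ in~\eqref{eq:outgoing}, with $|z|=1$. Dividing by $t^2$ and letting $t\to0$, we get $\gamma+z\cdot\mathbb S(y_*)z\geq c_*$. The three eigenvalues of $\mathbb S(y_*)$ are therefore at least $c_*-\gamma$. Since they add up to zero,
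\[
1\leq\sigma(y_*)\leq2(\gamma-c_*).\qedhere
\]
\end{proof}

\begin{remark}
At a stagnation point with $\Omega(y_*)\neq0$, the inequality $\sigma(y_*)\geq1$ is immediate from~\eqref{eq:stretch}. If that point is outgoing, the last display gives $\gamma\geq1/2+c_*$, which is~\cite[Theorem~3.8]{CIV26}.
\end{remark}

\section{Axisymmetric profiles}
\label{sec:axi}

Let $(r,\theta,z)$ be cylindrical coordinates, and assume that the components $U_r,U_\theta,U_z$ do not depend on $\theta$. By~\eqref{eq:U} neither does $\partial_\theta P$, which must then vanish because $P$ is periodic in $\theta$. As in~\cite[Theorem~4.5]{CIV26}, we eliminate first the swirl and then the azimuthal vorticity. Each step is one application of Lemma~\ref{lem:max}.

\begin{theorem}
\label{thm:axi}
A nontrivial axisymmetric profile has $\gamma\geq1/2$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:axi}]
Suppose $\gamma<1/2$. By the $\theta$ component of~\eqref{eq:U}, the $C^2$ function $\Gamma=rU_\theta=y_1U_2-y_2U_1$ satisfies
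\[
V\cdot\nabla\,\Gamma^2=-2(1-2\gamma)\Gamma^2 .
\]
By Lemma~\ref{lem:max}, the maximum of $\Gamma^2$ over $B$ is zero.

Thus in $B$ we have $\Omega=\Omega_\theta e_\theta$ and $\Omega\cdot\nabla U=(U_r/r)\Omega$. The functions $\Omega$ and $V_r=\gamma r+U_r$ vanish on the axis and are Lipschitz, so $|\Omega|+|V_r|\leq Cr$ in $B$. For $\varepsilon>0$, the function $F=r^{\varepsilon-2}|\Omega|^2$ therefore extends continuously by zero to the axis, and it attains a positive maximum over $B$ off the axis. At that point,~\eqref{eq:Omega} and $V\cdot\nabla r=V_r$ give
\[
V\cdot\nabla F=\Bigl(\varepsilon\,\frac{V_r}{r}-2(1+\gamma)\Bigr)F .
\]
This is negative when $C\varepsilon<2$, which contradicts Lemma~\ref{lem:max}.
\end{proof}

\section{Arbitrary stagnation points}
\label{sec:general}

When $\gamma<1/2$, the stagnation points found in Proposition~\ref{prop:stagnation} are saddles. We now show that every backward trajectory which carries vorticity converges to such a saddle. The trajectories which do so cannot fill an open set, whereas $\{\Omega\neq0\}$ is open.

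\begin{theorem}
\label{thm:general}
Every nontrivial profile has $\gamma\geq1/2$.
\end{theorem}

\begin{remark}
Two of the steps below adapt known arguments for gradient-like flows, and we prove both in full. Step~3 is a convergence result of the type proved by Hale and Raugel~\cite{HaleRaugel92}, obtained here through {\L}ojasiewicz's length estimate~\cite{Lojasiewicz84}. Step~4 is the cone argument behind the center-stable manifold theorem, and we use it as in the proofs that gradient descent avoids saddles~\cite{LSJR16,PanageasPiliouras16}. The use of $\Hh$ along backward trajectories is taken from~\cite{CIV26}. For a different treatment of nonisolated stagnation points, in the axisymmetric case, see~\cite{HouYang26}.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Suppose $\kappa:=1-2\gamma>0$. Since $V$ grows at most linearly, the equation $\dot y=-V(y)$ defines a flow $\Phi_s$ of diffeomorphisms of $\Rr^3$. By~\eqref{eq:B}, $\Phi_s(B)\subset B$ for $s\geq0$.

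For $a\in B$ write $y(s)=\Phi_s(a)$, and let $\Lambda$ be the compact set of limit points of $y(s)$ as $s\to\infty$. By~\eqref{eq:H},
\begin{equation}
\frac{d}{ds}\Hh(y(s))=\kappa|V(y(s))|^2,
\label{eq:Lyapunov}
\end{equation}
so $\Hh(y(s))$ increases to a limit $h$, and $\Hh=h$ on $\Lambda$. The set $\Lambda$ is invariant under the flow. Applying~\eqref{eq:Lyapunov} to trajectories in $\Lambda$, and then~\eqref{eq:gradH}, we find
\begin{equation}
V=0,\qquad \nabla\Hh=0,\qquad \Hh=h\qquad\mbox{on }\Lambda .
\label{eq:Lambda}
\end{equation}
Finally, define the compact set $\Sigma=\{y\in B\colon V(y)=0,\ \sigma(y)\geq1\}$.

\smallskip
\noindent\emph{Step 1. At a point $y_*\in\Sigma$, the Jacobian $M=\nabla V(y_*)$ has a positive eigenvalue and an eigenvalue with negative real part.}
If $\Omega(y_*)=0$, then $M=\gamma\,\mathrm{Id}+\mathbb S(y_*)$ has the eigenvalue $\gamma+\sigma(y_*)$. If $\Omega(y_*)\neq0$, then $M\Omega(y_*)=(1+\gamma)\Omega(y_*)$ by~\eqref{eq:Omega}. In both cases $M$ has a real eigenvalue of at least $1+\gamma$. Since $\operatorname{tr}M=3\gamma<1+\gamma$, the other two eigenvalues have a negative sum.

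\smallskip
\noindent\emph{Step 2. If $\Omega(a)\neq0$, then $\Lambda$ meets $\Sigma$.}
Otherwise $\sigma<1$ on $\Lambda$, so there is $\varepsilon>0$ with $\sigma(y(s))\leq1-\varepsilon$ for all large $s$. By~\eqref{eq:stretch}, along the trajectory we have $\frac{d}{ds}|\Omega|^2\geq2(1-\sigma)|\Omega|^2$. Hence $|\Omega(y(s))|$ stays positive and tends to infinity. This is impossible, as $\Omega$ is bounded on $B$.

\smallskip
\noindent\emph{Step 3. If $y_*\in\Lambda\cap\Sigma$, then $y(s)\to y_*$.}
Suppose not. By Step~1 the rank of $M$ is at least two, so $M$ is injective on $e^\perp$ for some unit vector $e$. Choose a closed ball $D$ centered at $y_*$, so small that $y(s)\notin D$ for arbitrarily large $s$, and that for some $c>0$,
\begin{equation}
|V(x)-V(x')|\geq c|x-x'|\qquad\mbox{whenever } x,x'\in D\mbox{ and } x\cdot e=x'\cdot e .
\label{eq:injective}
\end{equation}
The latter is possible because $\nabla V$ is continuous.

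There are disjoint time intervals $[s_n,s_n']$, with $s_n\to\infty$, on which $y(s)\in D$, and such that $y(s_n)\to y_*$ and $y(s_n')\in\partial D$. Passing to a subsequence, $y(s_n')\to y_\sharp\in\Lambda\cap\partial D$. As $V$ vanishes at both $y_*$ and $y_\sharp$,~\eqref{eq:injective} shows that $y_*\cdot e\neq y_\sharp\cdot e$. Let $I$ be the open interval between these two numbers, and let $D_I=\{x\in D\colon x\cdot e\in I\}$.

Let $x\in D_I$. For large $n$, the arc $y([s_n,s_n'])$ meets the plane through $x$ normal to $e$. By compactness, this plane contains a point $x'\in\Lambda\cap D$. Taylor's formula at $x'$, together with~\eqref{eq:Lambda} and~\eqref{eq:injective}, gives
\begin{equation}
|h-\Hh(x)|\leq C|x-x'|^2\leq Cc^{-2}|V(x)|^2\qquad\mbox{for all } x\in D_I .
\label{eq:Loj}
\end{equation}
The trajectory is not stationary, so $\Hh(y(s))<h$ for all $s$. By~\eqref{eq:Lyapunov},
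\[
-\frac{d}{ds}\sqrt{h-\Hh(y(s))}=\frac{\kappa|V(y(s))|^2}{2\sqrt{h-\Hh(y(s))}} .
\]
The right side is always positive. By~\eqref{eq:Loj}, it is at least a fixed positive multiple of $|V(y(s))|=|\dot y(s)|$ whenever $y(s)\in D_I$. Integrating in $s$, we see that the part of the trajectory in $D_I$ has finite length. But for each large $n$, the arc $y([s_n,s_n'])$ has length at least $|I|/2$ in $D_I$, a contradiction.

\smallskip
\noindent\emph{Step 4. For each $y_*\in\Sigma$ there is $\delta>0$ such that the closed set}
\[
W(y_*)=\{x\in\Rr^3\colon |\Phi_s(x)-y_*|\leq\delta\ \mbox{ for all } s\geq0\}
\]
\emph{has empty interior.}
By Step~1, for small $\beta>0$ the matrix $N=-M-\beta\,\mathrm{Id}$ has an eigenvalue with positive real part, and none on the imaginary axis. Split $\Rr^3=E_+\oplus E_-$ into the corresponding unstable and stable subspaces, so that $E_+\neq\{0\}$. Writing $z=z_++z_-$, define the quadratic form
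\[
Q(z)=\int_0^\infty\bigl(|e^{-tN}z_+|^2-|e^{tN}z_-|^2\bigr)\,dt .
\]
It is positive on $E_+\setminus\{0\}$. Differentiating $Q(e^{sN}z)$ at $s=0$ gives $\nabla Q(z)\cdot Nz=|z_+|^2+|z_-|^2\geq\frac12|z|^2$.

For $x,x'\in W(y_*)$, the difference $z(s)=\Phi_s(x)-\Phi_s(x')$ satisfies $\dot z=Nz+\beta z+O(\delta|z|)$, because $V\in C^2$. Therefore, if $\delta$ is small,
\[
\frac{d}{ds}Q(z)\geq2\beta Q(z)+\bigl(\tfrac12-C\delta\bigr)|z|^2\geq2\beta Q(z).
\]
Since $|z(s)|\leq2\delta$ for all $s\geq0$, this forces $Q(x-x')\leq0$. Thus no two points of $W(y_*)$ differ by a nonzero vector of $E_+$, and $W(y_*)$ contains no ball.

\smallskip
\noindent\emph{Step 5. Conclusion.}
Cover $\Sigma$ by finitely many open balls $\{|y-y_j|<\delta_j\}$, with $y_j\in\Sigma$ and $\delta_j$ given by Step~4. If $a\in B$ and $\Omega(a)\neq0$, then by Steps~2 and~3 the trajectory of $a$ converges to a point in one of these balls. Hence $\Phi_n(a)\in W(y_j)$ for some $j$ and some integer $n\geq0$. The set $\{a\in B\colon\Omega(a)\neq0\}$, which has nonempty interior by~\eqref{eq:B}, is thus covered by the countably many closed, nowhere dense sets $\Phi_{-n}(W(y_j))$. This contradicts Baire's theorem.
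\end{proof}

\begin{thebibliography}{99}

\bibitem{BKM84}
J.T.~Beale, T.~Kato, A.~Majda.
Remarks on the breakdown of smooth solutions for the 3-D Euler equations.
\textit{Comm. Math. Phys.}~\textbf{94}:61--66, 1984.

\bibitem{Chae07}
D.~Chae.
Nonexistence of self-similar singularities for the 3D incompressible Euler equations.
\textit{Comm. Math. Phys.}~\textbf{273}:203--215, 2007.

\bibitem{Chae15}
D.~Chae.
Euler's equations and the maximum principle.
arXiv:1308.1051, 2013.

\bibitem{ChaeShvydkoy13}
D.~Chae, R.~Shvydkoy.
On formation of a locally self-similar collapse in the incompressible Euler equations.
arXiv:1201.6009, 2012.

\bibitem{ChaeTsai14}
D.~Chae, T.-P.~Tsai.
Remark on Luo-Hou's ansatz for a self-similar solution to the 3D Euler equations.
arXiv:1402.4560, 2014.

\bibitem{Constantin94}
P.~Constantin.
Geometric and analytic studies in turbulence.
In \textit{Trends and Perspectives in Applied Mathematics}, Appl. Math. Sci.~\textbf{100}. Springer, 1994.

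\bibitem{CIV26}
P.~Constantin, M.~Ignatova, V.~Vicol.
On putative self-similarity for incompressible 3D Euler.
arXiv:2602.17570, 2026. Statement numbers refer to the revised version.

\bibitem{CIV26b}
P.~Constantin, M.~Ignatova, V.~Vicol.
Regularity for axisymmetric Navier-Stokes with an Euler length.
arXiv:2609.20762, 2026.

\bibitem{Elgindi25}
T.M.~Elgindi.
Dynamics of ideal fluid flows.
In \textit{International Congress of Mathematicians 2026}, Vol.~5, 285--306. SIAM, 2026.

\bibitem{HaleRaugel92}
J.K.~Hale, G.~Raugel.
Convergence in gradient-like systems with applications to PDE.
\textit{Z. Angew. Math. Phys.}~\textbf{43}:63--124, 1992.

\bibitem{HouYang26}
T.Y.~Hou, C.~Yang.
Nonexistence of critical axisymmetric self-similar Euler profiles.
arXiv:2612.31997, 2026.

\bibitem{IK26}
B.~Ingimarson, I.~Kukavica.
Lower bounds on the blowup rate of vorticity in the Euler equations.
arXiv:2603.17431, 2026.

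\bibitem{LSJR16}
J.D.~Lee, M.~Simchowitz, M.I.~Jordan, B.~Recht.
Gradient descent converges to minimizers.
arXiv:1602.04915, 2016.

\bibitem{LeonovBoichenko92}
G.A.~Leonov, V.A.~Boichenko.
Lyapunov's direct method in the estimation of the Hausdorff dimension of attractors.
\textit{Acta Appl. Math.}~\textbf{26}:1--60, 1992.

\bibitem{Lojasiewicz84}
S.~{\L}ojasiewicz.
Sur les trajectoires du gradient d'une fonction analytique.
In \textit{Seminari di Geometria 1982--1983}, 115--117. Universit\`a di Bologna, 1984.

\bibitem{NRS96}
J.~Ne\v{c}as, M.~R\r{u}\v{z}i\v{c}ka, V.~\v{S}ver\'ak.
On Leray's self-similar solutions of the Navier-Stokes equations.
\textit{Acta Math.}~\textbf{176}:283--294, 1996.

\bibitem{PanageasPiliouras16}
I.~Panageas, G.~Piliouras.
Gradient descent only converges to minimizers: non-isolated critical points and invariant regions.
arXiv:1605.00405, 2016.

\bibitem{Tsai98}
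T.-P.~Tsai.
On Leray's self-similar solutions of the Navier-Stokes equations satisfying local energy estimates.
\textit{Arch. Rational Mech. Anal.}~\textbf{143}:29--51, 1998.

\end{thebibliography}
\end{document}
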